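\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{defi}{Definition}
\newtheorem{rema}{Remark}
\newtheorem{prob}{Problem}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\vep}{\varepsilon}
\newcommand{\bR}{\mathbb R}
\newcommand{\bN}{\mathbb N}
\newcommand{\bS}{\mathbb S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\sD}{\mathsf D}
\newcommand{\sX}{\mathsf X}
\newcommand{\sM}{\mathsf M}
\newcommand{\sd}{\mathsf d}
\newcommand{\cdist}[1]{\mathsf c_{#1}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\pa}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}

\begin{document}

\title{No intermediate distortion growth for finite metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
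\keywords{metric dichotomies, bi-Lipschitz embeddings, distortion,
self-improvement, metric differentiation, winding number}
\subjclass[2020]{46B85, 51F30, 30L05, 28A75}

\begin{abstract}
For every class of host spaces, we show that the worst distortion needed to
embed an $n$-point metric space is either $O(\log n)$ or at least a positive
power of $n$. This follows from a polynomial dichotomy for Hilbert space:
either all finite Euclidean sets embed almost isometrically, or some $n$-point
subsets of a fixed finite-dimensional Euclidean space require distortion
$n^{\alpha}$. Both statements answer questions of Mendel. The proof is a
self-improvement argument in which volume takes the place of length.
\end{abstract}

\maketitle

\section{Introduction}

By Bourgain's embedding theorem \cite{Bou85}, every $n$-point metric space
embeds into Hilbert space with distortion $O(\log n)$, and this bound is
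attained \cite{LLR95}. If the host is a Euclidean space of fixed dimension,
the worst distortion is a power of $n$ \cite{Mat90}. We prove that no host
behaves in a way that is intermediate between these two examples.

Let $\cF$ be a class of metric spaces, possibly consisting of a single space.
For a finite metric space $\sM$, let $\cdist{\cF}(\sM)$ be the infimum of the
distortions of the embeddings of $\sM$ into members of $\cF$. Put
\[
\sD_n(\cF)=\sup_{|\sM|\le n}\cdist{\cF}(\sM),\qquad
\sD_n(\sX,\cF)=\sup_{\sM\subset\sX,\ |\sM|\le n}\cdist{\cF}(\sM).
\]
We say that a metric space $\sX$ is \emph{finitely represented} in $\cF$ if
$\sD_n(\sX,\cF)=1$ for all $n\ge2$.

Mendel and Naor \cite[Theorem 1.6]{MN08} proved, as conjectured in
\cite{ALN12}, that either $\sD_n(\cF)=1$ for all $n\ge2$, or
$\sD_n(\cF)\ge(\log n)^\alpha$ for some $\alpha>0$ and all large $n$. In
\cite{MN11} they ask which rates of growth are possible, and they point out
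that this gap is the only known restriction. The following problem is
Question~3 in Mendel's survey \cite{Men09}.

\begin{prob}\label{prob:gap}
Is there a host $\cF$ for which $\sD_n(\cF)$ is both $\omega(\log n)$ and
$n^{o(1)}$?
\end{prob}

The answer is negative.

\begin{theo}\label{theo:gap}
There is a universal constant $C$ such that, for every class $\cF$ of metric
spaces, one of the following holds.
\begin{enumerate}
\item $\sD_n(\cF)\le C\log n$ for all $n\ge2$.
\item There is $\alpha>0$ such that $\sD_n(\cF)\ge n^\alpha$ for all large $n$.
\end{enumerate}
\end{theo}

Theorem \ref{theo:gap} comes from a statement about Euclidean sets.
Matou\v{s}ek \cite{Mat92} showed that for every $p\in[1,\infty]$ the sequence
$\sD_n(L_p,\cF)$ is either identically $1$ or unbounded. Lower bounds of the
form $(\log n)^\alpha$ in the second case are known for $p=1$ \cite{BMW86} and
$p=\infty$ \cite{MN08}. Question~4 in \cite{Men09} asks for a quantitative
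statement for the other values of $p$, and singles out the following case.

\begin{prob}\label{prob:hilbert}
If $\ell_2$ is not finitely represented in $\cF$, how fast must
$\sD_n(\ell_2,\cF)$ grow?
\end{prob}

The growth is always polynomial, and it is witnessed by sets with a bounded
doubling constant.

\begin{theo}\label{theo:hilbert}
If $\ell_2$ is not finitely represented in $\cF$, then there are $k\in\bN$ and
$\alpha>0$ such that $\sD_n(\ell_2^{k+1},\cF)\ge n^\alpha$ for all large $n$.
\end{theo}

Both theorems are sharp, and the exponent has to depend on the host. Indeed,
let $\theta\in(0,1)$ and let $\cF$ consist of the $\theta$-snowflakes of all
finite metric spaces. Then $\sD_n(\cF)=\sD_n(\bR,\cF)=(n-1)^{1-\theta}$ by
\cite{MN11}.

We prove a separate dichotomy in each dimension. Let $\bS^k$ be the unit sphere
of $\ell_2^{k+1}$, and let $\cN^k_N$ be a maximal $\frac1N$-separated subset of
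$\bS^k$ with the Euclidean metric.

\begin{theo}\label{theo:rank}
Let $k\in\bN$. If no $k$-dimensional normed space is finitely represented in
$\cF$, then there is $\alpha>0$ such that $\cdist{\cF}(\cN^k_N)\ge N^\alpha$
for all large $N$.
\end{theo}

Two earlier approaches are relevant. The first is differentiation.
Matou\v{s}ek's proof, as presented in \cite{Men09}, applies Kirchheim's
theorem \cite{Kir94} to a limit of embeddings of bounded distortion, and gives
no rate. Metric differentiation has quantitative versions \cite{AS14}, but they
measure the error against the Lipschitz constant. An embedding with distortion
$D$ must then be differentiated with precision of order $1/D$. The usual
telescoping spends at least a power of $D$ scales on this, whereas
Theorem \ref{theo:rank} allows only $O(\log D)$ scales.

The second approach is self-improvement. Our starting point is the argument of
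Baudier, Swi\c{e}cicki and Swift \cite{BSS21} for thin Laakso structures, which
follows Johnson and Schechtman \cite{JS09}. One records the best stretching
constant at each scale. If the host omits a certain configuration, this
constant must change by a definite amount from one scale to the next, while its
total change is limited by the distortion. For subsets of the line, a
multiplicative argument of this kind gives a polynomial dichotomy
\cite{Mat92,MN11}, which is essentially the case $k=1$ of
Theorem \ref{theo:rank}. However, a maximally stretched pair of points controls
only one direction. After one passes to a pair that is maximally stretched in a
second direction, nothing is known about the first.

We apply self-improvement to $k$-dimensional volume, which treats all the
directions at once. Volume is detected by winding numbers modulo $2$ of
Lipschitz maps into $\bR^{k+1}$. It is compared with a measure weighted by the
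growth of balls, and this weight compensates for the lack of compactness of the
host. Near an extremal scale we obtain estimates like those satisfied by a cycle
of finite area. We then imitate, at a finite resolution, the proofs of
rectifiability by slicing due to White \cite{Whi99} and to Ambrosio and
Kirchheim \cite{AK00}. The principle that a topologically nontrivial set which
is nowhere flat must be large is due, in Euclidean spaces, to Bishop and Jones
\cite{BJ97} and David \cite{Dav04}. A qualitative result in metric spaces is in
\cite{DLD20}.

In Section \ref{sec:patch} we show that a sphere distorted by a factor $D$
contains, at a scale polynomial in $1/D$, an approximate copy of a set of
positive measure in $\bR^k$ whose distortion does not depend on $D$. The
self-improvement step is in Section \ref{sec:self}. In
Section \ref{sec:dich} we deduce Theorems \ref{theo:gap}--\ref{theo:rank}, and
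we give applications to subsets of Banach spaces and to non-positively curved
hosts.

\section{Patches in distorted spheres}\label{sec:patch}

Fix $k\in\bN$. In this section $c$ and $C$ denote positive constants that depend
only on $k$ and may change from line to line. Cubes are open and parallel to the
axes, and $|A|$ is the Lebesgue outer measure of $A$.

\begin{defi}[Patch]
Let $L\ge1$ and $\xi,r>0$. An \emph{$(L,\xi)$-patch at scale $r$} in a metric
space $(\sX,\sd)$ is a map $z\colon A\to\sX$, where $A\subset[0,1]^k$ and
$|A|\ge1/L$, such that for all $y,y'\in A$,
\[
\norm{y-y'}_\infty-\xi\le\frac{\sd(z(y),z(y'))}{r}\le L\norm{y-y'}_\infty+\xi .
\]
\end{defi}

\begin{theo}\label{theo:patch}
There is $L=L(k)$ such that for every $\xi\in(0,1)$ there is
$\beta=\beta(k,\xi)>0$ with the following property. If $D\ge2$ and $\sd$ is a
metric on $\bS^k$ such that
\begin{equation}\label{eq:bilip}
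\norm{x-x'}_2\le\sd(x,x')\le D\norm{x-x'}_2\qquad(x,x'\in\bS^k),
\end{equation}
then $(\bS^k,\sd)$ contains an $(L,\xi)$-patch at some scale $r\ge D^{-\beta}$.
\end{theo}

We fix such a metric for the rest of the section. Lipschitz constants and the
open balls $B(x,r)$ refer to $\sd$, and by convention $\sd(x,\emptyset)=1$. Let
$\mu$ be the normalized surface measure on $\bS^k$. By \eqref{eq:bilip},
\begin{equation}\label{eq:ball}
\mu(B(x,r))\ge c\,(r/D)^k\qquad(0<r\le1).
\end{equation}

\subsection{Winding parity and balanced cubes}

Call $H\colon\bS^k\to\bR^{k+1}$ \emph{admissible} if its coordinates are
$1$-Lipschitz. The next lemma is standard. It says that the parity of the
winding number can be computed along a ray in any coordinate direction.

\begin{lemm}\label{lemm:parity}
For every admissible $H$ there is a measurable function
$\chi_H\colon\bR^{k+1}\to\{0,1\}$ such that, for every $i$ and almost every $p$,
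\[
\chi_H(p)\equiv\#\{x\in\bS^k\colon H_j(x)=p_j\text{ for all }j\ne i,
\ H_i(x)>p_i\}\pmod 2 .
\]
\end{lemm}

\begin{proof}
Extend $H$ to a map $\bar H$ on the closed unit ball that is Lipschitz for the
Euclidean metric. By the area formula,
$w(p)=\sum_{x\in\bar H^{-1}(p)}\sgn\det\nabla\bar H(x)$ defines an integrable
integer-valued function. Fix $i$ and write $p=(y,t)$, where $t=p_i$. Let $g$
consist of the coordinates of $H$ other than $H_i$, and let $J$ be the Jacobian
of $g$ on $\bS^k$. For almost every $y$ the set $g^{-1}(y)$ is finite, and $J$ is
defined and nonzero on it.

For $\varphi\in C_c^\infty(\bR^{k+1})$ put
$\psi(y,t)=\int_{-\infty}^t\varphi(y,t')\,dt'$. The area formula and Stokes'
theorem for Lipschitz maps \cite[Sections 3.2 and 4.1]{Fed69} give
\[
\int w\varphi=\pm\int_{\bS^k}\psi(H)J\,d\mathcal H^k
=\pm\int_{\bR^k}\sum_{x\in g^{-1}(y)}\sgn J(x)\,\psi(y,H_i(x))\,dy,
\]
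with a sign that depends only on $i$. Hence, almost everywhere, $\pm w(y,t)$ is
the sum of $\sgn J(x)$ over the points $x\in g^{-1}(y)$ with $H_i(x)>t$. Let
$\chi_H$ be the parity of $w$.
\end{proof}

The \emph{majority} of $\chi_H$ on a cube $Q$ is the value that it takes on at
least half of $Q$, with ties broken arbitrarily. Let $\osc(H,Q)$ be the measure
of the set of points of $Q$ at which $\chi_H$ differs from its majority.

\begin{defi}[Balanced pair]
A pair $(H,Q)$ is \emph{balanced} if $H$ is admissible, $Q\subset\bR^{k+1}$ is a
cube of side at most $1$, and $\osc(H,Q)\ge2^{-k-2}|Q|$.
\end{defi}

\begin{lemm}\label{lemm:apriori}
Let $H$ be admissible and let $Q$ be a cube of side $r$.
\begin{enumerate}[(a)]
\item For some $i$, resampling the $i$-th coordinate of a uniformly random point
of $Q$ changes the value of $\chi_H$ with probability at least
$\frac{\osc(H,Q)}{(k+1)|Q|}$.
\item $\osc(H,Q)\le CrD^k\mu(H^{-1}Q)$.
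\end{enumerate}
\end{lemm}

\begin{proof}
Let $\theta=\osc(H,Q)/|Q|\le\frac12$. The values of $\chi_H$ at two independent
points of $Q$ differ with probability $2\theta(1-\theta)\ge\theta$. Passing from
one point to the other one coordinate at a time proves (a).

Let $g$ consist of the coordinates of $H$ other than $H_i$. By
Lemma \ref{lemm:parity}, if the value changes in (a), then almost surely the
vector of unchanged coordinates lies in $g(H^{-1}Q)$. This set has measure at
most $CD^k\mu(H^{-1}Q)$. Thus $\theta r^k\le CD^k\mu(H^{-1}Q)$, which is (b).
\end{proof}

\subsection{Choosing a scale by self-improvement}\label{sec:self}

Let $\eta\in(0,\frac14]$. It will be chosen in Section \ref{sec:construction} in
terms of $k$ and $\xi$, and the constants $c,C$ do not depend on it. Put
\[
a=\frac1{2k},\qquad s=k+\frac12+\eta,\qquad
W_r(E)=\int_E\mu(B(x,r))^a\,d\mu(x).
\]
Note that $W_r(E)$ is nondecreasing in $r$. The role of the best stretching
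constant is played by
\[
\Lambda=\sup\Big\{\frac{r^s}{W_r(H^{-1}Q)}\colon (H,Q)\text{ is balanced and }
Q\text{ has side }r\Big\}.
\]
Without the factor $r^\eta$, this ratio would be bounded by a power of $D$ at
all scales. A pair that nearly attains $\Lambda$ is one for which no passage to
a smaller scale gains much more than the $\eta$-th power of the ratio of the
scales.

\begin{lemm}\label{lemm:scale}
We have $c\le\Lambda<\infty$. If $(H_*,Q_*)$ is a balanced pair whose ratio is at
least $\Lambda/2$, then the side $r_*$ of $Q_*$ satisfies
$r_*\ge(cD^{-k-1})^{1/\eta}$.
\end{lemm}

\begin{proof}
For a balanced pair, Lemma \ref{lemm:apriori}(b) gives
$\mu(H^{-1}Q)\ge c(r/D)^k$. By \eqref{eq:ball} we get
$W_r(H^{-1}Q)\ge c(r/D)^{k+1/2}$, so its ratio is at most $CD^{k+1}r^\eta$.

On the other hand, the inclusion $\bS^k\to\bR^{k+1}$ is admissible, and its
winding parity is the indicator function of the unit ball. Some cube of side
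$(k+1)^{-1/2}$ has exactly half of its volume in this ball. Since $W_r\le1$, it
follows that $\Lambda\ge c$. Combining the two bounds proves the lemma.
\end{proof}

Fix such a pair $(H_*,Q_*)$ and put $U=H_*^{-1}Q_*$. \emph{From now on we divide
$\sd$, $H_*$ and $Q_*$ by $r_*$, and we multiply $\mu$ by a constant so that}
\[
W_1(U)=1.
\]
All the notions above refer to the rescaled metric and measure. After a
translation, $Q_*=(0,1)^{k+1}$. The choice of the pair says that
\begin{equation}\label{eq:extremal}
\rho^s\le2W_\rho(H^{-1}Q)\quad
\text{whenever $(H,Q)$ is balanced and $Q$ has side $\rho$.}
\end{equation}
The distortion $D$ will not appear again until we undo this normalization. We
first extend \eqref{eq:extremal} to cubes that are not balanced.

\begin{lemm}\label{lemm:allcubes}
If $H$ is admissible and $Q$ is a cube of side $\rho\le1$, then
\[
\osc(H,Q)\le2\rho^{\frac12-\eta}W_\rho(H^{-1}Q)\quad\text{and}\quad
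\osc(H,Q)\le\big(2W_\rho(H^{-1}Q)\big)^{\frac{k+1}s}.
\]
\end{lemm}

\begin{proof}
We use the Calder\'on--Zygmund decomposition. Let $E\subset Q$ be the set where
$\chi_H$ differs from its majority. Let $Q_i$ be the maximal dyadic subcubes of
$Q$, possibly $Q$ itself, in which $E$ has density at least $2^{-k-2}$, and let
$\rho_i$ be their sides. These cubes are disjoint and cover almost all of $E$.
The density of $E$ in $Q_i$ is at most $\frac12$, by the definition of $E$ if
$Q_i=Q$ and by maximality otherwise. Hence each $(H,Q_i)$ is balanced, and
\eqref{eq:extremal} gives $\sum\rho_i^s\le2W_\rho(H^{-1}Q)$. Both inequalities
follow from $|E|\le\sum\rho_i^{k+1}$ and $k+1-s=\frac12-\eta>0$.
\end{proof}

Permute the coordinates so that Lemma \ref{lemm:apriori}(a) holds for
$(H_*,Q_*)$ with $i=k+1$, and write $H_*=(g,u_*)$. The map
$g\colon\bS^k\to\bR^k$ is now fixed. For $E\subset\bS^k$ let
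\[
\pa yE\in\{0,1\}\quad\text{be the parity of }\#(g^{-1}(y)\cap E).
\]
We set $\pa yE=0$ on the null set of those $y$ whose fibre is infinite. For every
$1$-Lipschitz function $u$ we have $\chi_{(g,u)}(y,t)=\pa y{\{u>t\}}$ almost
everywhere. Since almost all fibres are finite, strict and non-strict
inequalities may be interchanged whenever we integrate over the level $t$.

Let $P\subset\bR^k$ be a cube of side $\rho$. The \emph{column} over $P$ is the
sequence of cubes
\[
Q_l=P\times\big(\tfrac{l\rho}2,\tfrac{l\rho}2+\rho\big),\qquad l=0,1,2,\dots
\]
Consecutive cubes share half of their volume. Therefore, if $\chi_H$ has
different majorities on $Q_l$ and $Q_{l+1}$, then
\begin{equation}\label{eq:switch}
\osc(H,Q_l)+\osc(H,Q_{l+1})\ge\tfrac12\rho^{k+1}.
\end{equation}

\begin{lemm}\label{lemm:column}
Let $0<\rho\le1$, let $P$ be either $\bR^k$ or a cube of side $\rho$, and let
$u,u'$ be $1$-Lipschitz functions.
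\begin{enumerate}[(a)]
\item If $E=\{u>0\}\cap g^{-1}P$, then
\[
\int_0^\rho\!\!\int_P\pa y{\{u>t\}}\,dy\,dt\le
\min\Big\{8\rho^{\frac12-\eta}W_\rho(E),\ 2\big(4W_\rho(E)\big)^{\frac{k+1}s}\Big\}.
\]
\item Let $E'=\{u>0,\ u'>0\}\cap g^{-1}P$. On every rectangle in
$(0,\infty)\times(\rho,\infty)$ whose sides are at least $\rho$, the function
$(t,t')\mapsto\int_P\pa y{\{u>t,\ u'>t'\}}\,dy$ has mean at most
$64\rho^{-\frac12-\eta}W_\rho(E')$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $H=(g,u)$ and suppose that $P$ is a cube. If the majority on $Q_0$ is $0$,
then $\int_{Q_0}\chi_H=\osc(H,Q_0)$. Otherwise \eqref{eq:switch} holds for some
$l$, because $\chi_H$ vanishes on $Q_l$ for large $l$. In both cases
$\int_{Q_0}\chi_H\le2\sum_l\osc(H,Q_l)$. Since
$\sum_lW_\rho(H^{-1}Q_l)\le2W_\rho(E)$, Lemma \ref{lemm:allcubes} gives (a). The
case $P=\bR^k$ follows by tiling.

For (b), consider first the square $(0,\rho)\times(\rho,2\rho)$ and write
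$t'=t+\sigma$ with $\sigma\in(0,2\rho)$. Then
$\{u>t,\ u'>t'\}=\{\min(u,u'-\sigma)>t\}$. Applying (a) for each $\sigma$ bounds
the mean over this square by $16\rho^{-\frac12-\eta}W_\rho(E')$. Subtracting
nonnegative constants from $u$ and $u'$ gives the same bound for every square of
side $\rho$ in $(0,\infty)\times(\rho,\infty)$. The rectangle is a union of such
squares whose total area is at most four times its own.
\end{proof}

\subsection{Localization}

The set $U$ may have very large diameter. We now find a bounded subset of $U$ on
which the parity is still nontrivial. The weight in $W_\rho$ removes the points
where balls grow quickly, and the superlinear bound in
Lemma \ref{lemm:column}(a) prevents the rest from being spread over many balls.

\begin{lemm}\label{lemm:local}
There are a constant $\tau\in(0,\frac12]$, depending only on $k$, and a
$1$-Lipschitz function $v$ such that the set $V=\{v>0\}$ satisfies $V\subset U$
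and $\mu(V)\le1$, and
\[
\int_\tau^1\!\!\int_{\bR^k}\pa y{\{v>t\}}\,dy\,dt\ge\tau .
\]
\end{lemm}

\begin{proof}
By Lemma \ref{lemm:apriori}(a), the set of $(y,t,t')\in(0,1)^{k+2}$ with
$\pa y{\{t<u_*<t'\}}=1$ has measure at least $c_0=2^{-k-3}/(k+1)$. Fix
$\rho\in(0,\frac1{20})$, depending only on $k$, such that the part of this set in
$(\rho,1-\rho)^{k+2}$ has measure at least $c_0/2$. For a function $u$ put
\[
I(u)=\frac1\rho\int_0^\rho\!\!\int_{\bR^k}\pa y{\{u>t\}}\,dy\,dt .
\]
For $t_1,t_2\in(0,1)$ consider
\[
v_0=\min\{u_*-t_1,\ t_2-u_*,\ g_1,\ 1-g_1,\dots,g_k,\ 1-g_k\}.
\]
Then $\{v_0>0\}\subset U$. If $y\in(\rho,1-\rho)^k$ and $0<t<\rho$, the sets
$\{v_0>t\}$ and $\{t_1+t<u_*<t_2-t\}$ agree on $g^{-1}(y)$. So the mean of
$I(v_0)$ over $(t_1,t_2)$ is at least $c_0/2$, and we fix $t_1,t_2$ with
$I(v_0)\ge c_0/2$.

Choose $\vep>0$ so that $128\rho^{-1}\vep^a=c_0/4$, and let
\[
G=\{x\colon\mu(B(x,\rho))\ge\vep\,\mu(B(x,1))\}.
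\]
Then $W_\rho(U\setminus G)\le\vep^aW_1(U)=\vep^a$. Let $Z$ be a maximal
$2\rho$-separated subset of $G$. For $R\in(4\rho,5\rho)$ put
$v_R=\min\{v_0,R-\sd(\cdot,Z)\}$, and let $u'=\sd(\cdot,Z)-2\rho$. We have
\[
\{v_0>t\}\setminus\{v_R>t\}=\{v_0>t,\ u'\ge R-t-2\rho\},\qquad
\{v_0>0,\ u'>0\}\subset U\setminus G.
\]
Apply Lemma \ref{lemm:column}(b) on $(0,\rho)\times(\rho,3\rho)$. It shows that
the mean of $I(v_0)-I(v_R)$ over $R$ is at most $128\rho^{-1}\vep^a$. Hence we
can fix $R$ with $I(v_R)\ge c_0/4$.

For nonempty $J\subset Z$ let $v_J$ be the minimum of $v_0$ and of the functions
$R-\sd(\cdot,z)$, $z\in J$. The set $\{v_R>t\}$ is the union of the sets
$\{v_{\{z\}}>t\}$, so inclusion--exclusion modulo $2$ gives
$I(v_R)\le\sum_JI(v_J)$.

Every ball $B(x,5\rho)$ contains at most $1/\vep$ points of $Z$. Indeed, for such
points $z$ the balls $B(z,\rho)$ are disjoint subsets of $B(x,6\rho)$, and each
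has measure at least $\vep\mu(B(z,1))\ge\vep\mu(B(x,6\rho))$. Therefore
$\sum_JW_\rho(\{v_J>0\})\le2^{1/\vep}W_1(U)=2^{1/\vep}$.

Put $b_J=\rho I(v_J)/2$. Since $g(U)\subset(0,1)^k$, we have $b_J\le1$. By
Lemma \ref{lemm:column}(a), $b_J^{s/(k+1)}\le4W_\rho(\{v_J>0\})$. As
$\frac s{k+1}\le1-\frac1{4k+4}$, we obtain
\[
\frac{\rho c_0}8\le\sum_Jb_J\le4\cdot2^{1/\vep}\max_Jb_J^{1/(4k+4)}.
\]
Thus $b_J\ge\tau$ for some $J$, where $\tau\in(0,\frac12]$ depends only on $k$.
Let $v=v_J$. The integral of $\pa y{\{v>t\}}$ over $\bR^k\times(0,1)$ is at least
$2\tau$, and the levels $t<\tau$ contribute at most $\tau$. Finally, $V$ has
diameter at most $10\rho<1$, so $\mu(V)^{1+a}\le W_1(V)\le1$.
\end{proof}

\subsection{Construction of the patch}\label{sec:construction}

We fix the parameters first. The constants $c_1,K,\gamma,m,\kappa_0$ defined by
\[
c_1=\frac{\tau}{2\cdot3^k},\quad K=\frac{4\cdot3^k}{\tau},\quad
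128K\gamma^a=\frac{c_1}4,\quad m=\Big\lceil\frac{3^kK}\gamma\Big\rceil,\quad
\kappa_0=\frac{c_1}{16m}
\]
depend only on $k$, and $10\kappa_0\le\tau$. Let $M\ge100$, to be chosen in terms
of $k$ and $\xi$, and put
\[
\kappa_j=\kappa_0(20M)^{-j}\quad(0\le j\le m^2),\qquad
\delta=c_2\,\kappa_{m^2}/M .
\]
Here $c_2>0$ depends only on $k$ and is small enough for the finitely many
inequalities of the form $C\delta\le\kappa_j/M$ used below. Finally, choose
$\eta\in(0,\frac14]$ so that
\[
\delta^{-\eta}\le2.
\]

Let $P(y,\rho)\subset\bR^k$ be the cube with center $y$ and side $\rho$. Let
$\varphi(y)$ be the mean of $\pa{y'}{\{v>t\}}$ over
$(y',t)\in P(y,\delta)\times(\tau,1)$. Then $0\le\varphi\le1$, the function
$\varphi$ vanishes outside $(-1,2)^k$, and $\int\varphi\ge\tau$ by
Lemma \ref{lemm:local}. Hence $|\{\varphi\ge c_1\}|\ge\tau/2$. Let $Y$ be the set
of points $y$ such that $\varphi(y)\ge c_1$ and
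\begin{equation}\label{eq:maximal}
\mu\big(V\cap g^{-1}P(y,\rho)\big)\le K\rho^k\quad\text{for all }\rho>0.
\end{equation}
Since $\mu(V)\le1$, the Hardy--Littlewood maximal inequality shows that
\eqref{eq:maximal} fails on a set of measure at most $3^k/K$. Thus
$|Y|\ge\tau/4$.

For $y\in Y$, define the set of \emph{heavy points} over $y$ by
\[
T_y=\{x\in g^{-1}P(y,\delta)\colon v(x)>\delta,\
\mu(B(x,\delta))\ge\gamma\delta^k\}.
\]
By \eqref{eq:maximal},
\begin{equation}\label{eq:light}
W_\delta(E)\le K\gamma^a\delta^{k+\frac12}\quad\text{whenever }
E\subset\big(\{v>\delta\}\cap g^{-1}P(y,\delta)\big)\setminus T_y .
\end{equation}

The heavy points form a bounded number of well separated clusters. To see this,
take a maximal $2\delta$-separated subset of $T_y$. The balls of radius $\delta$
around its points are disjoint and lie in $V\cap g^{-1}P(y,3\delta)$, so it has
at most $m$ points. The $m^2+1$ intervals $[\kappa_j/M,10\kappa_j]$ are disjoint,
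so one of them contains no distance between these points. Denote the
corresponding $\kappa_j$ by $\kappa(y)$. Being at distance less than
$\kappa(y)/M$ is then an equivalence relation on these points. Let
$Z_y\subset T_y$ be a set of representatives. With $\kappa=\kappa(y)$, we have
\begin{equation}\label{eq:clusters}
\#Z_y\le m,\qquad \sd(z,z')>10\kappa\ \ (z\ne z'\in Z_y),\qquad
\sd(x,Z_y)\le\frac{2\kappa}M\ \ (x\in T_y).
\end{equation}

A \emph{tent} of height $\kappa\in\{\kappa_0,\dots,\kappa_{m^2}\}$ is a function
$u=\kappa-\sd(\cdot,z)$ with $v(z)>\tau$. For a tent we have
$\{u>0\}\subset\{v>9\kappa\}$. Put
\[
\Phi_u(y)=\int_0^\infty\pa y{\{u>t\}}\,dt=\int_0^\kappa\pa y{B(z,t)}\,dt,
\]
and let $\Phi_u(y,\rho)$ be the mean of $\Phi_u$ over $P(y,\rho)$. If the fibre
over $y$ has a single point $x$ in $B(z,\kappa)$, then
$\Phi_u(y)=\kappa-\sd(x,z)$. So the regularity of $\Phi_u$ controls how the
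fibres move.

\begin{lemm}\label{lemm:tent}
Let $y\in Y$, let $u$ be a tent of height $\kappa$, and let $H=(g,u)$.
\begin{enumerate}[(a)]
\item If $\delta\le\rho\le8\kappa$, the column over $P(y,\rho)$ satisfies
$\sum_l\osc(H,Q_l)\le C\rho^{k+1}$.
\item If $\rho=2^j\delta\le8\kappa$ for an integer $j\ge0$, then
$|\Phi_u(y,\rho)-\Phi_u(y,\delta)|\le C\rho$. If $y'\in Y$ and
$\norm{y-y'}_\infty\le\kappa$, then
\[
|\Phi_u(y,\delta)-\Phi_u(y',\delta)|\le C(\norm{y-y'}_\infty+\delta).
\]
\item Let $J\subset(0,\infty)$ be an interval disjoint from $u(T_y)$. Then
$\chi_H$ has the same majority on all the cubes of the column over $P(y,\delta)$
that lie in $P(y,\delta)\times J$.
\end{enumerate}
\end{lemm}

\begin{proof}
(a) Let $3Q_l$ be the cube concentric with $Q_l$ of side $3\rho$, and let
$\mu_l=\mu(V\cap H^{-1}(3Q_l))$. If some $x\in H^{-1}Q_l$ satisfies
$\mu(B(x,\rho))\ge\rho^k$, then $\mu_l\ge\rho^k$, because
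$B(x,\rho)\subset V\cap H^{-1}(3Q_l)$. In this case
$\osc(H,Q_l)\le\rho^{k+1}\le\rho\mu_l$. Otherwise
$W_\rho(H^{-1}Q_l)\le\rho^{1/2}\mu_l$, and Lemma \ref{lemm:allcubes} gives
$\osc(H,Q_l)\le2\rho^{1-\eta}\mu_l\le4\rho\mu_l$. Each point lies in at most six
of the cubes $3Q_l$, so $\sum_l\mu_l\le6K(3\rho)^k$ by \eqref{eq:maximal}.

(b) The cubes $Q_l$ with even $l$ tile $P(y,\rho)\times(0,\infty)$. Let $b$ be
$\rho$ times the sum of their majorities. By (a), the mean of $|\Phi_u-b|$ over
$P(y,\rho)$ is at most $C\rho$. Hence the mean of $\Phi_u$ over any subcube of
side at least $\rho/4$ is within $C\rho$ of $\Phi_u(y,\rho)$. Summing over the
dyadic scales gives the first assertion. For the second, take the least
$\rho=2^j\delta$, $j\ge0$, with $\rho\ge\norm{y-y'}_\infty$. Then
$4\rho\le8\kappa$, and both $P(y,\rho)$ and $P(y',\rho)$ lie in $P(y,4\rho)$. So
$|\Phi_u(y,\rho)-\Phi_u(y',\rho)|\le C\rho$, and we apply the first assertion at
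$y$ and at $y'$.

(c) For these cubes \eqref{eq:light} applies to $H^{-1}Q_l$. By
Lemma \ref{lemm:allcubes},
$\osc(H,Q_l)\le4K\gamma^a\delta^{k+1}<\frac14\delta^{k+1}$, which excludes
\eqref{eq:switch}.
\end{proof}

Next we show that over each point of $Y$ one of the clusters has odd parity.

\begin{lemm}\label{lemm:odd}
Let $y\in Y$ and $\kappa=\kappa(y)$. There is $z(y)\in Z_y$ such that
$u=\kappa-\sd(\cdot,z(y))$ is a tent, and
\[
\Phi_u(y,\delta)\ge\kappa-\frac{3\kappa}M,\qquad
\mu(B(z(y),2\kappa))\ge c\kappa^k .
\]
\end{lemm}

\begin{proof}
Choose $(y',t,t')$ uniformly in
$P(y,\delta)\times(\tau,1)\times(\frac\kappa2,\kappa)$. We have
$\pa{y'}{\{v>t\}}=1$ with probability at least $c_1$. The probability that
$|t-v(z)|\le\kappa$ for some $z\in Z_y$ is at most $4m\kappa\le c_1/4$. Apply
Lemma \ref{lemm:column}(b) at scale $\delta$ to the functions $v-\delta$ and
$\sd(\cdot,Z_y)-2\kappa/M$. By \eqref{eq:clusters} and \eqref{eq:light}, the
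probability that
\[
\pa{y'}{\{v>t,\ \sd(\cdot,Z_y)>t'\}}=1
\]
is at most $64\delta^{-\eta}K\gamma^a\le c_1/4$.

If $|t-v(z)|>\kappa$ for all $z\in Z_y$, then $\{v>t\}$ is the disjoint union of
$\{v>t,\ \sd(\cdot,Z_y)>t'\}$ and of the closed balls of radius $t'$ around the
points $z\in Z_y$ with $v(z)>t$. So with probability at least $c_1/2$ one of
these balls has odd parity. Therefore some $z=z(y)\in Z_y$ with $v(z)>\tau$
satisfies $\pa{y'}{B(z,t')}=1$ with probability at least $c_1/(2m)$. For the tent
$u=\kappa-\sd(\cdot,z)$ and $H=(g,u)$, this reads
\begin{equation}\label{eq:odd}
\int_{P(y,\delta)\times(0,\kappa/2)}\chi_H\ge\frac{c_1}{4m}\kappa\delta^k .
\end{equation}

By \eqref{eq:clusters}, the interval $J=(0,\kappa-2\kappa/M)$ is disjoint from
$u(T_y)$. Consider the common majority given by Lemma \ref{lemm:tent}(c). If it
were $0$, then by Lemma \ref{lemm:tent}(a) the left side of \eqref{eq:odd} would
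be at most $C\delta^{k+1}$, contrary to the choice of $\delta$. So it is $1$, and
Lemma \ref{lemm:tent}(a) gives
$\Phi_u(y,\delta)\ge\kappa-2\kappa/M-C\delta\ge\kappa-3\kappa/M$.

By Lemma \ref{lemm:tent}(b), $\Phi_u(y,\rho)\ge\kappa/2$ for some
$\rho\ge c\kappa$. Using Lemma \ref{lemm:column}(a) at scale $\kappa$, we get
\[
c\kappa^{k+1}\le\int_{\bR^k}\Phi_u\le16\kappa^{1/2}W_\kappa(B(z,\kappa))
\le16\kappa^{1/2}\mu(B(z,2\kappa))^{1+a}.
\]
Since $k+\frac12=k(1+a)$, the last assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:patch}]
The function $\kappa(y)$ takes at most $m^2+1$ values, and $Y\subset(-1,2)^k$.
By subadditivity of outer measure, there are a value $\kappa$ and a set
$Y'\subset\{y\in Y\colon\kappa(y)=\kappa\}$ such that $Y'$ lies in a closed cube
of side $\kappa$ and $|Y'|\ge c\kappa^k$.

Fix $y_0\in Y'$. For $y\in Y'$ the ball $B(z(y),2\kappa)$ lies in
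$V\cap g^{-1}P(y_0,8\kappa)$. By \eqref{eq:maximal} and Lemma \ref{lemm:odd}, a
$4\kappa$-separated subset of $z(Y')$ has at most $C$ points. Hence there is
$Y''\subset Y'$ such that $|Y''|\ge c\kappa^k$ and $z(Y'')$ has diameter at most
$8\kappa$.

Let $y,y'\in Y''$. Put $\Delta=\sd(z(y),z(y'))$ and $u=\kappa-\sd(\cdot,z(y))$.
By \eqref{eq:clusters}, the points of $Z_{y'}$ other than $z(y')$ are at distance
more than $2\kappa$ from $z(y)$. Therefore, on $T_{y'}$ we have
\[
u\le b:=\max\Big\{\kappa-\Delta+\frac{2\kappa}M,\ 0\Big\}.
\]
Apply Lemma \ref{lemm:tent}(c) at $y'$ with $J=(b,\infty)$. The common majority
is $0$, so Lemma \ref{lemm:tent}(a) gives $\Phi_u(y',\delta)\le b+C\delta$.
Together with Lemma \ref{lemm:odd} and Lemma \ref{lemm:tent}(b), this yields
\[
\min\{\Delta,\kappa\}-\frac{5\kappa}M-C\delta
\le\Phi_u(y,\delta)-\Phi_u(y',\delta)\le C(\norm{y-y'}_\infty+\delta).
\]
Now $\Delta\le8\min\{\Delta,\kappa\}$. Moreover, $g$ has $1$-Lipschitz
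coordinates, and $g(z(y))\in P(y,\delta)$ for all $y\in Y$. We conclude that
\[
\norm{y-y'}_\infty-\frac\kappa M\le\sd(z(y),z(y'))
\le C\norm{y-y'}_\infty+\frac{C\kappa}M .
\]

The constants $c,C$ do not depend on $M$, so we may choose $M$ with
$\max\{1,C\}/M\le\xi$. After translating $Y''$ and dividing it by $\kappa$, we
obtain an $(L,\xi)$-patch at scale $\kappa$, with $L=L(k)$. In the original
metric its scale is $\kappa r_*\ge\kappa_{m^2}(cD^{-k-1})^{1/\eta}$, by
Lemma \ref{lemm:scale}. Since $D\ge2$, this is at least $D^{-\beta}$ for some
$\beta=\beta(k,\xi)$.
\end{proof}

\section{Polynomial dichotomies}\label{sec:dich}

\subsection{From patches to normed spaces}

Since $L$ does not depend on the distortion, a qualitative differentiation
theorem is now enough. Kirchheim's theorem \cite{Kir94} states that if $f$ is a
Lipschitz map from $\bR^k$ to a metric space, then for almost every $y_0$ there
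is a seminorm $\norm{\cdot}$ on $\bR^k$ such that
\begin{equation}\label{eq:kirchheim}
\sd(f(y),f(y'))=\norm{y-y'}+o(\norm{y-y_0}_2+\norm{y'-y_0}_2).
\end{equation}

\begin{lemm}\label{lemm:limit}
Let $L\ge1$. Suppose that for every $\xi>0$ some member of $\cF$ contains an
$(L,\xi)$-patch at some scale. Then some $k$-dimensional normed space is finitely
represented in $\cF$.
\end{lemm}

\begin{proof}
Take $(L,\xi_j)$-patches $z_j\colon A_j\to(\sX_j,\sd_j)$ at scales $r_j$, with
$\sX_j\in\cF$ and $\xi_j\to0$. We may assume that the closures of the sets $A_j$
converge to a compact set $A$ in the Hausdorff metric. Every neighborhood of $A$
contains some $A_j$, so $|A|\ge1/L$. For each $y\in A$ choose $y_j\in A_j$ with
$y_j\to y$, and define
\[
\sd_\infty(y,y')=\lim_{j,\mathcal U}\frac{\sd_j(z_j(y_j),z_j(y_j'))}{r_j},
\]
where $\mathcal U$ is a nonprincipal ultrafilter. Then
$\norm{y-y'}_\infty\le\sd_\infty(y,y')\le L\norm{y-y'}_\infty$, and
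$(A,\sd_\infty)$ is finitely represented in $\cF$.

Embed $(A,\sd_\infty)$ isometrically into $\ell_\infty$, and extend the embedding
coordinatewise to a Lipschitz map $f\colon\bR^k\to\ell_\infty$. Let $y_0$ be a
density point of $A$ at which \eqref{eq:kirchheim} holds. For each $w\in\bR^k$
there are points $y_t(w)\in A$ with $y_t(w)=y_0+tw+o(t)$ as $t\to0^+$. Then
$\sd_\infty(y_t(w),y_t(w'))/t\to\norm{w-w'}$. It follows that
$\norm{\cdot}\ge\norm{\cdot}_\infty$ is a norm, and that $(\bR^k,\norm{\cdot})$
is finitely represented in $\cF$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:rank}]
Let $L=L(k)$ be as in Theorem \ref{theo:patch}. By Lemma \ref{lemm:limit} there
is $\xi\in(0,1)$ such that no member of $\cF$ contains an $(L,2\xi)$-patch. Let
$\beta=\beta(k,\xi)$.

Suppose that $f\colon\cN^k_N\to\sX\in\cF$ has distortion at most $D$, where
$D\ge2$. Rescale the metric of $\sX$ so that $f$ is noncontracting and
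$D$-Lipschitz. Regard the image of $f$ as a subset of $\ell_\infty$, and extend
$f$ to a $D$-Lipschitz map $\tilde f\colon\bS^k\to\ell_\infty$. The metric
\[
\sd(x,x')=\max\{\norm{x-x'}_2,\ \norm{\tilde f(x)-\tilde f(x')}_\infty\}
\]
satisfies \eqref{eq:bilip}, and $f$ is an isometry on $(\cN^k_N,\sd)$.

Take an $(L,\xi)$-patch in $(\bS^k,\sd)$ at a scale $r\ge D^{-\beta}$, and move
each of its points to a nearest point of $\cN^k_N$. Distances change by at most
$2D/N$. If $2D/N\le\xi r$, we obtain an $(L,2\xi)$-patch in $\sX$, which is
impossible. Hence $D^{1+\beta}>\xi N/2$, and the theorem holds for every
$\alpha<1/(1+\beta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:hilbert}]
Choose a finite set $\sM\subset\ell_2$ and $\vep>0$ with
$\cdist{\cF}(\sM)>1+\vep$. By Dvoretzky's theorem \cite{Dvo61} there is $k$ such
that $\sM$ embeds with distortion at most $1+\vep$ into every $k$-dimensional
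normed space. No such space is then finitely represented in $\cF$. Since
$\#\cN^k_N\le(3N)^{k+1}$, it suffices to apply Theorem \ref{theo:rank} with
$N=\lfloor n^{1/(k+1)}/3\rfloor$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:gap}]
If $\ell_2$ is finitely represented in $\cF$, then
$\cdist{\cF}(\sM)\le\cdist{\ell_2}(\sM)$ for every finite $\sM$, and (1) follows
from Bourgain's theorem. Otherwise (2) follows from Theorem \ref{theo:hilbert}.
\end{proof}

\subsection{Subsets of Banach spaces and non-positively curved hosts}

The same gap appears when the spaces to be embedded are taken from a fixed Banach
space.

\begin{coro}\label{coro:banach}
Let $\mathfrak X$ be an infinite-dimensional Banach space and let $\cF$ be a
class of metric spaces. Then either
$\sD_n(\mathfrak X,\cF)\le\sD_n(\mathfrak X,\ell_2)$ for all $n$, or there is
$\alpha>0$ such that $\sD_n(\mathfrak X,\cF)\ge n^\alpha$ for all large $n$.
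\end{coro}

\begin{proof}
The first alternative holds if $\ell_2$ is finitely represented in $\cF$.
Otherwise apply Theorem \ref{theo:hilbert}, and use that $\ell_2^{k+1}$ is
isomorphic to a subspace of $\mathfrak X$.
\end{proof}

For non-positively curved hosts the normed space in Theorem \ref{theo:rank} can
be identified, so no dimensions are lost to Dvoretzky's theorem.

\begin{coro}
Let $\cF$ be a class of $\mathrm{CAT}(0)$ spaces. If $\ell_2^k$ is not finitely
represented in $\cF$, then there is $\alpha>0$ such that
$\cdist{\cF}(\cN^k_N)\ge N^\alpha$ for all large $N$.
\end{coro}

\begin{proof}
In a $\mathrm{CAT}(0)$ space, the sum of the squared diagonals of a quadrilateral
is at most the sum of its squared sides. A normed space that is finitely
represented in $\cF$ therefore satisfies
$\norm{x+y}^2+\norm{x-y}^2\le2\norm x^2+2\norm y^2$. Applying this to $x+y$ and
$x-y$ gives the reverse inequality, so the norm is Euclidean. Now use
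Theorem \ref{theo:rank}.
\end{proof}

\begin{rema}
Theorem \ref{theo:hilbert} fails if $\ell_2$ is replaced by $L_p$ with $p\ne2$.
Indeed, $L_p$ is not finitely represented in $\ell_2$, and yet
$\sD_n(L_p,\ell_2)=O(\log n)$. We do not settle the part of Mendel's question
that concerns $p\notin\{1,2,\infty\}$. By Corollary \ref{coro:banach} and its
proof, it only remains to treat hosts in which $\ell_2$ is finitely represented.
\end{rema}

\begin{thebibliography}{BMW86}

\bibitem[AK00]{AK00} L.~Ambrosio and B.~Kirchheim, \emph{Currents in metric
spaces}, Acta Math. \textbf{185} (2000), 1--80.

\bibitem[ALN$^+$12]{ALN12} S.~Arora, L.~Lov\'asz, I.~Newman, Y.~Rabani,
Y.~Rabinovich, and S.~Vempala, \emph{Local versus global properties of metric
spaces}, SIAM J. Comput. \textbf{41} (2012), 250--271.

\bibitem[AS14]{AS14} J.~Azzam and R.~Schul, \emph{A quantitative metric
differentiation theorem}, Proc. Amer. Math. Soc. \textbf{142} (2014), 1351--1357.

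\bibitem[BSS21]{BSS21} F.~Baudier, K.~Swi\c{e}cicki, and A.~Swift, \emph{No
dimension reduction for doubling subsets of $\ell_q$ when $q>2$ revisited},
arXiv:2103.05080 (2021).

\bibitem[BJ97]{BJ97} C.~J. Bishop and P.~W. Jones, \emph{Wiggly sets and limit
sets}, Ark. Mat. \textbf{35} (1997), 201--224.

\bibitem[Bou85]{Bou85} J.~Bourgain, \emph{On Lipschitz embedding of finite metric
spaces in Hilbert space}, Israel J. Math. \textbf{52} (1985), 46--52.

\bibitem[BMW86]{BMW86} J.~Bourgain, V.~Milman, and H.~Wolfson, \emph{On type of
metric spaces}, Trans. Amer. Math. Soc. \textbf{294} (1986), 295--317.

\bibitem[Dav04]{Dav04} G.~David, \emph{Hausdorff dimension of uniformly non flat
sets with topology}, Publ. Mat. \textbf{48} (2004), 187--225.

\bibitem[DLD20]{DLD20} G.~C. David and E.~Le Donne, \emph{A note on topological
dimension, Hausdorff measure, and rectifiability}, Proc. Amer. Math. Soc.
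\textbf{148} (2020), 4299--4304.

\bibitem[Dvo61]{Dvo61} A.~Dvoretzky, \emph{Some results on convex bodies and
Banach spaces}, Proc. Internat. Sympos. Linear Spaces (Jerusalem, 1960), 1961,
123--160.

\bibitem[Fed69]{Fed69} H.~Federer, \emph{Geometric measure theory}, Springer,
1969.

\bibitem[JS09]{JS09} W.~B. Johnson and G.~Schechtman, \emph{Diamond graphs and
super-reflexivity}, J. Topol. Anal. \textbf{1} (2009), 177--189.

\bibitem[Kir94]{Kir94} B.~Kirchheim, \emph{Rectifiable metric spaces: local
structure and regularity of the Hausdorff measure}, Proc. Amer. Math. Soc.
\textbf{121} (1994), 113--123.

\bibitem[LLR95]{LLR95} N.~Linial, E.~London, and Y.~Rabinovich, \emph{The
geometry of graphs and some of its algorithmic applications}, Combinatorica
\textbf{15} (1995), 215--245.

\bibitem[Mat90]{Mat90} J.~Matou\v{s}ek, \emph{Bi-Lipschitz embeddings into
low-dimensional Euclidean spaces}, Comment. Math. Univ. Carolin. \textbf{31}
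(1990), 589--600.

\bibitem[Mat92]{Mat92} J.~Matou\v{s}ek, \emph{Ramsey-like properties for
bi-Lipschitz mappings of finite metric spaces}, Comment. Math. Univ. Carolin.
\textbf{33} (1992), 451--463.

\bibitem[Men09]{Men09} M.~Mendel, \emph{Metric dichotomies}, Limits of graphs in
group theory and computer science, EPFL Press, 2009; arXiv:0710.1994.

\bibitem[MN08]{MN08} M.~Mendel and A.~Naor, \emph{Metric cotype}, Ann. of Math.
(2) \textbf{168} (2008), 247--298.

\bibitem[MN11]{MN11} M.~Mendel and A.~Naor, \emph{A note on dichotomies for
metric transforms}, arXiv:1102.1800 (2011).

\bibitem[Whi99]{Whi99} B.~White, \emph{Rectifiability of flat chains}, Ann. of
Math. (2) \textbf{150} (1999), 165--184.

\end{thebibliography}

\end{document}
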